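\documentclass[leqno,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cO}{\mathcal O}
\newcommand{\fr}{\mathfrak}
\newcommand{\bg}{\mathbf}
\newcommand{\hot}{\mathbin{\widehat\otimes}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ind}{ind}

\begin{document}
\title{Bounded multiplicities for homogeneous spaces\\ of arbitrary algebraic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

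\begin{abstract}
Let $G$ be a real linear algebraic group, not necessarily reductive, and $H$ an algebraic subgroup. Suppose that every complex coadjoint orbit meets $\fr h^\perp$ in at most half its dimension. We prove that the spaces of $H$-invariant distribution vectors of the irreducible unitary representations of $G$ have uniformly bounded dimension. In particular, every real algebraic symmetric space has bounded multiplicities. For complex groups, and with non-unitary representations allowed, the condition is necessary and sufficient both for finiteness and for boundedness. This extends a criterion of Kobayashi and Oshima beyond reductive groups.
\end{abstract}

\noindent{\bf MSC 2020:} primary 22E45; secondary 14F10, 14M27, 43A85.

\tableofcontents

\section{Introduction and statement of main results}

A homogeneous space of a complex reductive group is {\it spherical} if it contains an open orbit of a Borel subgroup. Kobayashi and Oshima \cite{KO} found the analytic meaning of this property. For a real reductive group $G$ and an algebraic subgroup $H$, the complexification of $G/H$ is spherical exactly when $\dim\Hom_H(E,\chi)$ is bounded, where $E$ runs over the irreducible Casselman--Wallach representations of $G$ and $\chi$ over the characters of $H$.

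The problem we consider is what becomes of this theorem when $G$ is an arbitrary linear algebraic group. Borel subgroups are then of no direct use: a nilpotent group is its own Borel subgroup, and its multiplicities are often infinite. To our knowledge, finiteness of multiplicities has been open in this generality even for symmetric spaces.

We first formulate the geometric condition. Bold letters denote complex linear algebraic groups, and German letters their Lie algebras. An {\it additive character} of $\bg H$ is an algebraic homomorphism $\ell:\bg H\to(\C,+)$, which we identify with its differential. If $\bg H$ is connected, every character $\chi$ of $\fr h$ is uniquely a sum $\chi_a+\chi_m$, where $\chi_a$ is additive and $\chi_m$ is a linear combination of differentials of algebraic homomorphisms $\bg H\to\C^\times$. For $\bg H\subset\bg G$ we put
\[
 \fr h^\perp_\chi:=\{\xi\in\fr g^*:\xi|_{\fr h}=\chi\}.
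\]

\begin{df}\label{df:sph}
Let $\bg H$ be a connected algebraic subgroup of $\bg G$, with an additive character $\ell$. We call $(\bg H,\ell)$ {\it spherical} in $\bg G$ if
\begin{equation}\label{eq:sph}
 \dim(\cO\cap\fr h^\perp_\ell)\le\tfrac12\dim\cO
\end{equation}
for every coadjoint orbit $\cO\subset\fr g^*$. We omit $\ell$ when it is zero.
\end{df}

For reductive $\bg G$ and $\ell=0$ this is the usual notion (Remark \ref{rem:red}).

By a {\it real algebraic group} we mean an open subgroup $G$ of $\bg G(\R)$, where $\bg G$ is defined over $\R$. We consider two classes of smooth representations of $G$. The first consists of the spaces $\pi^\infty$ of smooth vectors of irreducible unitary representations. The second consists of the {\it Mackey representations} (Definition \ref{df:mackey}), which arise from the little group method when Schwartz induction is used and unitarity is dropped. For reductive $G$ they are the irreducible Casselman--Wallach representations. All functionals below are continuous.

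Here is our main result.

\begin{thm}\label{thm:A}
For every real algebraic group $G$ there is a constant $C(G)$ with the following property. Let $\bg H\subset\bg G$ be a connected algebraic subgroup, and $\chi$ a character of $\fr h$ such that $(\bg H,\chi_a)$ is spherical. Then
\[
 \dim\Hom_{\fr h}(E,\chi)\le C(G)
\]
whenever $E$ is a Mackey representation of $G$, or $E=\pi^\infty$ for an irreducible unitary representation $\pi$ of $G$.
\end{thm}

The constant does not depend on $\bg H$, and $\bg H$ need not be defined over $\R$. For complex groups the converse holds.

\begin{thm}\label{thm:B}
Let $G$ be a complex linear algebraic group, regarded as a real one. Let $H$ be a connected complex algebraic subgroup, with an additive character $\ell$. Denote by $\mathcal X_\ell$ the set of continuous characters of $H$ which agree with $e^{\ell-\bar\ell}$ on the unipotent radical of $H$. The following three conditions are equivalent:
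\begin{enumerate}
\item[\rm(i)] $(H,\ell)$ is spherical in $G$.
\item[\rm(ii)] $\dim\Hom_H(E,\chi)$ is bounded, as $E$ runs over the Mackey representations of $G$ and $\chi$ over $\mathcal X_\ell$.
\item[\rm(iii)] $\dim\Hom_H(E,\chi)<\infty$ for all such $E$ and $\chi$.
\end{enumerate}
\end{thm}

The fixed point group of an involution always satisfies \eqref{eq:sph} with $\ell=0$. This settles the case of symmetric spaces.

\begin{cor}\label{cor:sym}
Let $\sigma$ be an algebraic involution of a real algebraic group $G$, and $H$ an open subgroup of $G^\sigma$.
\begin{enumerate}
\item[\rm1)] We have $\dim\Hom_H(E,\chi)\le C(G)$ for every $E$ as in Theorem \ref{thm:A} and every character $\chi$ of $H$ which is trivial on the unipotent radical of $H$.
\item[\rm2)] The multiplicities in the Plancherel decomposition of $L^2(G/H)$ are at most $C(G)$ almost everywhere.
\end{enumerate}
\end{cor}

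Here $L^2(G/H)$ is the space of square-integrable half-densities.

\begin{remark}
The closest earlier results concern the following classes of groups.
\begin{enumerate}
\item[1)] {\it Reductive groups.} The boundedness criterion is due to Kobayashi--Oshima \cite{KO}; see \cite{KS,AGM} for other approaches. Finiteness for symmetric spaces goes back to van den Ban \cite{Ban}. A dimension inequality of the form \eqref{eq:sph} for individual nilpotent orbits was used by Aizenbud--Gourevitch \cite{AG}.
\item[2)] {\it Nilpotent groups.} Corwin, Greenleaf and Gr\'elaud \cite{CGG} expressed the Plancherel multiplicities through the generic intersections $\cO\cap\fr h^\perp_\ell$. Benoist \cite{Be2} related the Lagrangian property of an individual intersection to the finite length of a corresponding $\fr g$-module.
\item[3)] {\it Non-reductive symmetric spaces.} Benoist \cite{Be1} proved multiplicity one for exponential groups, and Lipsman \cite{Li} treated certain semidirect products.
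\end{enumerate}
We take from \cite{AGM} the method of bounding multiplicities by the degree of a holonomic module. The reduction by little groups is that of Mackey and Duflo \cite{Du}, and its version for Schwartz spaces is due to du Cloux \cite{dC}.
\end{remark}

For real groups we claim only the sufficiency of \eqref{eq:sph}. It is not enough to impose this inequality on generic orbits, or on real points; see Examples \ref{ex:gen} and \ref{ex:real}.

\medskip\noindent
{\bf Organization of the paper.}
Section \ref{sec:strategy} describes the four steps of the argument, and Sections \ref{sec:geom} to \ref{sec:conv} carry them out. Section \ref{sec:app} treats symmetric spaces, branching laws and semidirect products.

\medskip\noindent
{\bf Notation:}
$\cS(G)$ is the Schwartz space of $G$. The group $G$ acts on it by left translations. For real $Y\in\fr g$ we write
\[
 L(Y)f(g)=\tfrac{d}{dt}\big|_0f(e^{-tY}g),\qquad R(Y)f(g)=\tfrac{d}{dt}\big|_0f(ge^{tY}),
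\]
and we extend $L$ and $R$ complex linearly. We set $\dim\emptyset=-\infty$.

\section{Strategy of the proof}\label{sec:strategy}

\noindent{\bf Step 1.} Borel pairs (Section \ref{sec:geom}).

We replace the Borel subgroup by a family of pairs $(\bg B,\beta)$, where $\beta$ is an additive character of $\bg B$. There are usually infinitely many double cosets $\bg Hg\bg B$, but only those on which $\ell$ and $\beta$ are compatible matter. A dimension count shows that \eqref{eq:sph} leaves finitely many of these.

\medskip\noindent{\bf Step 2.} A bound for equivariant distributions (Section \ref{sec:D}).

The finiteness in Step 1 makes the equivariance equations on $G$ holonomic. The equations have bounded degree, and this bounds the number of their tempered solutions.

\medskip\noindent{\bf Step 3.} Proof of Theorem \ref{thm:A} (Section \ref{sec:rep}).

We show that each representation $E$ is generated by a generalized eigenvector of some Borel pair. This embeds $\Hom_{\fr h}(E,\chi)$ into one of the solution spaces of Step 2.

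\medskip\noindent{\bf Step 4.} Proof of Theorem \ref{thm:B} (Section \ref{sec:conv}).

If \eqref{eq:sph} fails, there are uncountably many compatible double cosets. Each carries a tempered semi-invariant measure, and only countably many characters occur.

\section{Borel pairs and double cosets}\label{sec:geom}

All groups in this section are complex. The main result is Proposition \ref{prop:cosets}.

\subsection{Borel pairs}

For a character $\chi$ of the Lie algebra of a connected algebraic group, $\chi_a$ vanishes on semisimple elements and $\chi_m$ vanishes on nilpotent elements. The decomposition $\chi=\chi_a+\chi_m$ is compatible with algebraic homomorphisms. For a coadjoint orbit $\cO$ of $\bg G$, a subalgebra $\fr k\subset\fr g$ and a character $\chi$ of $\fr k$, put
\[
 \delta(\cO;\fr k,\chi):=\dim(\cO\cap\fr k^\perp_\chi)-\tfrac12\dim\cO .
\]

\begin{df}
A {\it Borel pair} of $\bg G$ is a spherical pair $(\bg B,\beta)$ such that $\fr b_\beta^\perp$ meets only finitely many coadjoint orbits.
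\end{df}

This notion depends only on the identity component of $\bg G$. The following operations preserve Borel pairs:
\begin{itemize}
\item taking products;
\item taking inverse images under a quotient map $\bg G\to\bg G/\bg N$;
\item enlarging $\bg B$ while extending $\beta$, which makes $\fr b_\beta^\perp$ smaller.
\end{itemize}
The next lemma gives one more such operation.

\begin{lemma}\label{lem:little}
Let $\bg A$ be a commutative normal unipotent subgroup of $\bg G$, and $\bg Q$ the stabilizer of some $\nu\in\fr a^*$. Let $\bg A\subset\bg B\subset\bg Q$ with $\bg B$ connected, and let $\lambda$ be a character of $\fr b$ with $\lambda|_{\fr a}=\nu$. Then
\[
 \cO\mapsto\cO':=\{\xi|_{\fr q}:\xi\in\cO,\ \xi|_{\fr a}=\nu\}
\]
is a bijection between the coadjoint orbits of $\bg G$ and of $\bg Q$ which contain an extension of $\nu$. Moreover,
\[
 \dim\cO=\dim\cO'+2\dim\bg G/\bg Q,\qquad
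 \delta(\cO;\fr b,\lambda)=\delta(\cO';\fr b,\lambda).
\]
In particular, if $(\bg B,\lambda)$ is a Borel pair of $\bg Q$, then it is one of $\bg G$.
\end{lemma}

\begin{proof}
Put $d=\dim\bg G/\bg Q$, and let $r:\fr g^*\to\fr q^*$ be the restriction. Suppose $\xi|_{\fr a}=\nu$. Since $[\fr a,[\fr a,\fr g]]=0$, we have $\bg A\xi=\xi+\ad^*(\fr a)\xi$. The annihilator of $\ad^*(\fr a)\xi$ is $\{Y:\nu([Y,\fr a])=0\}=\fr q$. Thus $\bg A\xi$ is the whole fibre of $r$ through $\xi$.

The points of $\cO=\bg G\xi$ lying over $\nu$ therefore form the set $\bg Q\xi=r^{-1}(\cO')$. This gives the bijection and the formula for $\dim\cO$. It also shows that $\cO\cap\fr b_\lambda^\perp$ is the inverse image under $r$ of the corresponding intersection in $\fr q^*$. The fibres of $r$ have dimension $d$, so the two values of $\delta$ agree.
\end{proof}

\subsection{Jacobi groups}

\begin{df}
A {\it Jacobi datum} consists of a Levi decomposition $\bg G=\bg R\ltimes\bg U$, an $\bg R$-stable decomposition $\fr u=W\oplus\fr z$, and a form $\nu\in\fr z^*$. We require that $\bg G$ centralize $\fr z$, that $[W,W]\subset\fr z$, and that $\nu([\cdot,\cdot])$ be non-degenerate on $W$.
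\end{df}

The reductive group $\bg R$ may be disconnected, and $W$ and $\fr z$ may be zero. Our inductions will end at such data, because of the following standard fact.

\begin{lemma}\label{lem:heis}
Let $\bg G$ be defined over $k=\R$ or $\C$, with unipotent radical $\bg U$. Suppose that every commutative normal unipotent $k$-subgroup has dimension at most one. Then the centre $\fr z$ of $\fr u$ has dimension at most one, and $[\fr u,\fr u]\subset\fr z$. Consequently, any injective $\bg G$-invariant form $\nu\in\fr z^*$ is part of a Jacobi datum in which $\bg R$ and $W$ are defined over $k$.
\end{lemma}

\begin{proof}
We may assume $\fr u\ne0$, so that $\dim\fr z=1$. Let $\fr z_2=\{Y\in\fr u:[Y,\fr u]\subset\fr z\}$. It commutes with $[\fr u,\fr u]$ by the Jacobi identity. Hence $\fr z_2\cap([\fr u,\fr u]+\fr z)$ is commutative, and so equals $\fr z$. Thus the derived algebra of the nilpotent algebra $\fr u/\fr z$ meets its centre trivially, and is zero. Now take a Levi factor $\bg R$ and an $\bg R$-stable complement $W$ to $\fr z$.
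\end{proof}

\begin{lemma}\label{lem:jac}
Given a Jacobi datum, let $\bg B_R$ be a Borel subgroup of $\bg R$, and $\Lambda\subset W$ a $\bg B_R$-stable Lagrangian subspace. Put $\bg B=\bg B_R\ltimes\exp(\Lambda+\fr z)$. Let $\lambda$ be a character of $\fr b$ with $\lambda|_\Lambda=0$ and $\lambda|_{\fr z}=\nu$. Then $\delta(\cO;\fr b,\lambda)=0$ for every orbit $\cO$ which meets $\fr b^\perp_\lambda$, and $(\bg B,\lambda_a)$ is a Borel pair.
\end{lemma}

\begin{proof}
For $\eta\in\fr r^*$ and $w\in W$, let $\xi_{\eta,w}$ be the image of $(\eta,0,\nu)\in\fr r^*\oplus W^*\oplus\fr z^*$ under $\Ad^*(\exp w)$. For $w'\in W$ and $Y\in\fr r$ we have
\[
 \xi_{\eta,w}(w')=-\nu([w,w']),\qquad
 \xi_{\eta,w}(Y)=\eta(Y)+\tfrac12\nu([w,[w,Y]]).
\]
So $(\eta,w)$ are coordinates on $\{\xi:\xi|_{\fr z}=\nu\}$, and the coadjoint orbits in this set are the products $\bg R\eta\times W$.

The form $\xi_{\eta,w}$ vanishes on $\Lambda$ exactly when $w\in\Lambda$. In that case the quadratic term vanishes for $Y\in\fr b_R$. Hence
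\[
 \fr b^\perp_\lambda=\{\eta\in\fr r^*:\eta|_{\fr b_R}=\lambda|_{\fr b_R}\}\times\Lambda .
\]
Every non-empty intersection of the first factor with a coadjoint orbit of $\bg R$ is Lagrangian \cite[Theorem 3.3.7]{CG}. This proves the first assertion. It also applies to $\lambda_a$, which is zero on $\fr b_R$. For $\lambda_a$ the first factor meets only nilpotent orbits, and these are finite in number.
\end{proof}

\subsection{Relevant double cosets}

Let $\bg H$ and $\bg B$ be connected algebraic subgroups of $\bg G$, with additive characters $\ell$ and $\beta$. We call $\bg Hg\bg B$ {\it relevant} for $(\ell,\beta)$ if
\[
 \ell(\Ad(g)Y)=\beta(Y)\quad\text{for all }Y\in\fr b\cap\Ad(g)^{-1}\fr h .
\]

\begin{prop}\label{prop:cosets}
{\rm1)} Let $(\bg B,\beta)$ be a Borel pair, and suppose that \eqref{eq:sph} holds for the orbits which meet $\fr b^\perp_\beta$. Then only finitely many double cosets are relevant for $(\ell,\beta)$.

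{\rm2)} Let $\lambda$ be any character of $\fr b$. Suppose that some orbit $\cO$ violates \eqref{eq:sph} and satisfies $\delta(\cO;\fr b,\lambda)=0$. Then uncountably many double cosets are relevant for $(\ell,\lamb_a)$.
\end{prop}

\begin{proof}
We take $\lambda=\beta$ in case 1). Consider
\[
 Z=\{(g,\xi)\in\bg G\times\fr b_\lambda^\perp:\Ad^*(g)\xi\in\fr h^\perp_\ell\}.
\]
The fibre of $Z$ over $g$ is non-empty exactly when $\ell\circ\Ad(g)$ and $\lambda$ agree on $\fr b\cap\Ad(g)^{-1}\fr h$. It is then an affine space, whose dimension is the codimension of $D=\bg Hg\bg B$. Hence the part $Z_D$ of $Z$ over $D$ is either empty or irreducible of dimension $\dim\bg G$. If it is non-empty, we see by taking additive parts that $D$ is relevant for $(\ell,\lambda_a)$. In case 1) the converse holds as well.

Next let $Z_\cO$ be the part of $Z$ where $\xi\in\cO$. The map $(g,\xi)\mapsto(\xi,\Ad^*(g)\xi)$ sends it onto $(\cO\cap\fr b_\lambda^\perp)\times(\cO\cap\fr h_\ell^\perp)$, with fibres of dimension $\dim\bg G-\dim\cO$. Therefore
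\[
 \dim Z_\cO=\dim\bg G+\delta(\cO;\fr b,\lambda)+\delta(\cO;\fr h,\ell).
\]
In case 1), $Z$ is a finite union of sets $Z_\cO$, so $\dim Z\le\dim\bg G$. The non-empty sets $Z_D$ are then dense in distinct irreducible components of $Z$, and their number is finite. In case 2), $\dim Z>\dim\bg G$. A complex variety is not a countable union of subvarieties of smaller dimension, so uncountably many $Z_D$ are non-empty.
\end{proof}

\begin{remark}\label{rem:red}
Let $\bg G$ be reductive, $\bg B$ a Borel subgroup and $\ell=0$. All double cosets are relevant for $(0,0)$, and every coadjoint orbit meets some $\fr b^\perp_\lambda$. By Lemma \ref{lem:jac} and Proposition \ref{prop:cosets}, Definition \ref{df:sph} then says that $\bg B$ has finitely many orbits on $\bg G/\bg H$.
\end{remark}

\section{Equivariant tempered distributions}\label{sec:D}

In this section we prove the following estimate.

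\begin{thm}\label{thm:dist}
For every real algebraic group $G$ there is a constant $C(G)$ with the following property. Let $\bg H,\bg B\subset\bg G$ be connected algebraic subgroups, and $\chi,\lambda$ characters of $\fr h,\fr b$. Suppose that only finitely many double cosets are relevant for $(\chi_a,\lambda_a)$. Then the space of $T\in\cS(G)'$ such that
\begin{equation}\label{eq:equiv}
 T\circ L(Y)=\chi(Y)T,\qquad T\circ R(Y')=-\lambda(Y')T
 \qquad(Y\in\fr h,\ Y'\in\fr b)
\end{equation}
has dimension at most $C(G)$.
\end{thm}

\subsection{Holonomicity}

Let $A_n$ be the Weyl algebra of $\C^n$. Let a connected algebraic group $\bg K$ act linearly on $\C^n$, and let $V_Y$ be the vector field by which $Y\in\fr k$ acts on functions. Fix a character $c$ of $\fr k$. We call a point $z$, or its orbit, {\it relevant} if $c_a$ vanishes on the Lie algebra $\fr k_z$ of its stabilizer.

\begin{prop}\label{prop:hol}
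Let $I$ be the ideal of a closed $\bg K$-stable subset of $\C^n$ which contains only finitely many relevant orbits. Then
\[
 M=A_n\Big/\Big(A_nI+\sum_{Y\in\fr k}A_n(V_Y-c(Y))\Big)
\]
is holonomic (possibly zero).
\end{prop}

\begin{proof}
The action of $\bg K$ on $A_n$ descends to a rational action on $M$. Its differential is
\begin{equation}\label{eq:alpha}
 Y\cdot m=V_Ym-c(Y)m .
\end{equation}
We prove that every $\bg K$-stable submodule $M'\subset M$ is holonomic, by Noetherian induction on its support $Z$. We may assume $Z\neq\emptyset$.

Choose an irreducible component of $Z$. If it has a dense orbit, let $Z'$ be that orbit. Otherwise, obtain $Z'$ by removing from the component its singular locus, the other components, and the closures of its relevant orbits. In both cases $Z'$ is non-empty, smooth, $\bg K$-stable and open in $Z$. Put $X=\C^n\setminus(Z\setminus Z')$.

We claim that the second case cannot occur. Let $N\subset M'|_X$ be the subsheaf annihilated by the ideal of $Z'$. It is a $\bg K$-equivariant quasi-coherent sheaf on $Z'$. By Kashiwara's equivalence \cite[\S1.6]{HTT}, $N$ has support $Z'$ and is, up to a twist by a line bundle, a coherent $\mathcal D_{Z'}$-module. Such a module is projective over the structure sheaf on a dense open set \cite[\S3.3]{HTT}. Hence $N/\fr m_zN\ne0$ for some $z\in Z'$.

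Let $Y\in\fr k_z$ be nilpotent. Choose local coordinates $(x,t)$ at $z$ with $Z'=\{t=0\}$. Then
\[
 V_Y=\sum_i a_i\partial_{x_i}+\sum_{j,k}b_{jk}t_k\partial_{t_j},\qquad a_i(z)=0 .
\]
So $V_Y$ acts on $N/\fr m_zN$ by the scalar $-\sum_jb_{jj}(z)$. Up to sign this is the trace of $Y$ on the conormal space of $Z'$ at $z$, which is zero. By \eqref{eq:alpha}, $Y$ acts on the rational $\bg K_z$-module $N/\fr m_zN$ by the scalar $-c(Y)$. As $Y$ is nilpotent, $c(Y)=0$. It follows that $c_a$ vanishes on $\fr k_z$. Thus $z$ is relevant, which proves the claim.

Therefore $Z'$ is an orbit. The symbols of all $V_Y$ vanish on the characteristic variety of $M$, and hence on that of $M'$. So the characteristic variety of $M'|_X$ lies in the conormal bundle of $Z'$, and $M'|_X$ is holonomic. Its direct image $j_*(M'|_X)$ under $j:X\hookrightarrow\C^n$ is holonomic \cite[\S3.2]{HTT}. The kernel of $M'\to j_*(M'|_X)$ is $\bg K$-stable and has smaller support, so it is holonomic by induction. Hence so is $M'$.
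\end{proof}

\subsection{The number of solutions}

We give $A_n$ the Bernstein filtration, and write $e(M)$ for the multiplicity of a holonomic module $M$.

\begin{fact}[{\cite[\S3]{AGM}}]\label{fact:AGM}
If $M$ is holonomic, then $\dim\Hom_{A_n}(M,\cS(\R^n)')\le e(M)$.
\end{fact}

We recall the argument. The support of $\operatorname{gr}M$ is a cone of dimension $n$ in $\C^{2n}$. It meets the complexification of a generic real Lagrangian subspace only at $0$. Using the metaplectic representation, we may assume that this subspace is $\{x=0\}$. Then $M$ is finite over $\C[x]$, so it is a flat vector bundle, of rank $e(M)$. Its distribution solutions on $\R^n$ form a space of dimension at most this rank.

\begin{lemma}\label{lem:deg}
Fix $n$ and $d$. The multiplicities of the holonomic modules $A_n/J$, where $J$ is a left ideal generated by elements of degree at most $d$, are bounded.
\end{lemma}

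\begin{proof}
The number of generators can be fixed, so these ideals are parametrized by an affine space. Let $P$ be an irreducible closed subvariety of this space. Let $\mathcal M$ be the universal cyclic module over $A_n\otimes\C[P]$, with the filtration induced from $A_n$. Then $\operatorname{gr}\mathcal M$ is finitely generated over a polynomial ring over $\C[P]$. By generic freeness, it is flat over a dense open subset of $P$.

Over that subset the filtration commutes with specialization, and the Hilbert function of the specialized module is constant. By Noetherian induction, only finitely many Hilbert functions occur.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dist}]
Fix a closed embedding $\bg G\subset SL_m$ over $\R$, and put $n=m^2$. Let $I$ be the ideal of $\bg G$ in $\C[M_m(\C)]$, and choose $d\ge2$ such that $I$ is generated in degrees at most $d$. The group $\bg K=\bg H\times\bg B$ acts on $M_m(\C)=\C^n$ by $x\mapsto hxb^{-1}$. The vector fields $V_{(Y,Y')}=L(Y)+R(Y')$ are linear and have zero divergence.

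The restriction $\cS(\R^n)\to\cS(G)$ is surjective. So the solutions $T$ of \eqref{eq:equiv} embed into $\cS(\R^n)'$. There they are annihilated by $I$ and by all $V_{(Y,Y')}-c(Y,Y')$, where $c(Y,Y')=\lambda(Y')-\chi(Y)$.

The stabilizer of $g\in\bg G$ has Lie algebra $\{(\Ad(g)Y',Y'):Y'\in\fr b\cap\Ad(g)^{-1}\fr h\}$. Hence the relevant $\bg K$-orbits in $\bg G$ are the relevant double cosets. We conclude by Proposition \ref{prop:hol}, Fact \ref{fact:AGM} and Lemma \ref{lem:deg}. The bound depends only on $n$ and $d$.
\end{proof}

\section{Representations generated by a Borel pair}\label{sec:rep}

This section completes the proof of Theorem \ref{thm:A}. We may and do take $G$ to be Zariski dense in $\bg G$. All subgroups, apart from those occurring in Borel pairs and the group $\bg H$, are defined over $\R$.

\subsection{Mackey representations}

Let $Q\subset G$ be a real algebraic subgroup, and $E$ a smooth Fr\'echet representation of $Q$ of moderate growth. The {\it Schwartz induction} $\ind_Q^GE$ is the image of $\cS(G)\hot E$ under
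\[
 \varphi\mapsto\Big(g\mapsto\int_Qq\cdot\varphi(gq)\,dq\Big),
\]
with the quotient topology. Here $dq$ is a left Haar measure. We use the following properties.

\begin{fact}[\cite{dC,CS}]\label{fact:ind}
Schwartz induction is exact and transitive. For a nuclear representation $E'$ of $G$ we have $\ind_Q^G(E\hot E')\simeq(\ind_Q^GE)\hot E'$. If $E$ is a character $\chi$, then $\ind_Q^G\chi$ is the largest Hausdorff quotient of $\cS(G)$ on which the right translations by $Q$ act through $\chi^{-1}\Delta_Q^{-1}$, where $\Delta_Q$ is the modular function.
\end{fact}

Let $\bg A$ be a commutative unipotent group. We call $\nu\in\fr a^*$ {\it imaginary} if $e^\nu$ is a unitary character of $A=\bg A(\R)$.

Consider a Jacobi datum over $\R$ with imaginary $\nu$, so that $G=R\ltimes U$. Let $\omega$ be the Stone--von Neumann representation of $U$ with central character $e^\nu$. The Weil representation extends it to $\widetilde R\ltimes U$, where $\widetilde R$ is the pull-back to $R$ of the metaplectic double cover of $Sp(W(\R))$.

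\begin{df}\label{df:mackey}
The {\it Mackey representations} of real algebraic groups $G$ are those obtained by the following rules.
\begin{enumerate}
\item[(M0)] For a Jacobi datum as above, take $\tau\hot\omega^\infty$, where $\tau$ is an irreducible genuine Casselman--Wallach representation of $\widetilde R$.
\item[(M1)] For a normal unipotent subgroup $N$, take the pull-back of a Mackey representation of $G/N$.
\item[(M2)] For a commutative normal unipotent subgroup $A$ and an imaginary $\nu\in\fr a^*$ with stabilizer $Q$, take $\ind_Q^GE_1$. Here $E_1$ is a Mackey representation of $Q$ on which $A$ acts by $e^\nu$.
\end{enumerate}
\end{df}

\subsection{Generating maps}

\begin{df}
A {\it generating map} for a smooth representation $E$ of $G$ is a continuous $G$-map $p:\cS(G)\to E$, with dense image, such that
\[
 p\circ R(Y)=-\lambda(Y)p\qquad(Y\in\fr b).
\]
Here $\lambda$ is a character of $\fr b$, and $(\bg B,\lambda_a)$ is required to be a Borel pair of $\bg G$.
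\end{df}

\begin{prop}\label{prop:gen}
Every representation $E$ as in Theorem \ref{thm:A} has a generating map.
\end{prop}

Let $\pi$ be a Hilbert representation of moderate growth. A {\it Borel vector} of $\pi$ is a non-zero distribution vector $v$ with $d\pi(Y)v=\lambda(Y)v$ for $Y\in\fr b$, where $(\bg B,\lambda_a)$ is a Borel pair.

\begin{lemma}\label{lem:vec}
If $\pi$ has a Borel vector and $\pi^\infty$ is topologically irreducible, then $\pi^\infty$ has a generating map.
\end{lemma}

\begin{proof}
A distribution vector $v$ is a finite sum of derivatives of vectors in the Hilbert space. Hence $p(f)=\int_Gf(g)\pi(g)v\,dg$ defines a continuous $G$-map $\cS(G)\to\pi^\infty$. It is non-zero, so its image is dense. The eigenvalue of $p$ under $R(Y)$ differs from $-\lambda(Y)$ by a multiple of $\operatorname{tr}\ad Y$. This does not change the additive part.
\end{proof}

\begin{lemma}\label{lem:M0}
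In the situation of {\rm(M0)}, realize $\tau$ as the space of smooth vectors of a Hilbert representation $\mathcal H$ of $\widetilde R$. Put $\pi=\mathcal H\otimes\omega$. Then $\pi^\infty=\tau\hot\omega^\infty$, this space is topologically irreducible, and $\pi$ has a Borel vector.
\end{lemma}

\begin{proof}
The space $\tau\otimes\omega^\infty$ is invariant under $G$, and also under the direct product $\widetilde R\times U$. It is therefore dense in the smooth vectors of both groups \cite[\S1]{Po}. The operators $d\omega(\fr r)$ are quadratic expressions in $d\omega(\fr u)$. So the two enveloping algebras act on $\tau\otimes\omega^\infty$ through the same algebra of operators, and the two spaces of smooth vectors coincide. Since $\omega^\infty$ is nuclear, they equal $\tau\hot\omega^\infty$. The same holds for the contragredient. Hence the tensor product of distribution vectors of $\mathcal H$ and $\omega$ is a distribution vector of $\pi$.

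The algebra $\omega(\cS(U))$ contains all operators of rank one with Schwartz kernel. So a non-zero closed invariant subspace of $\pi^\infty$ contains $x\otimes\omega^\infty$ for some $x\ne0$ in $\tau$. The set of $x$ with this property is closed and $\widetilde R$-stable, and irreducibility follows.

Let $P_0=M_0A_0N_0$ be the identity component of a minimal parabolic subgroup of $R$. Choose a Borel subgroup $\bg B_R$ of $\bg R$ in its complexification. By Casselman's subrepresentation theorem and automatic continuity \cite[Chapters 3 and 11]{Wa}, the distribution vectors of $\mathcal H$ contain a non-zero finite-dimensional $\fr p_0$-module. By Lie's theorem, they contain a $\fr b_R$-eigenvector $v_1$.

Let $W_0$ be a maximal $P_0$-stable isotropic subspace of $W(\R)$, and put $W_1=W_0^\perp/W_0$. The group $A_0$ acts trivially on $W_1$, since otherwise its highest weight space would be isotropic and $P_0$-stable. Hence $N_0$ also acts trivially. The compact group $M_0$ preserves a positive compatible complex structure on $W_1$. One of its eigenspaces, together with $W_0$, defines a $P_0$-stable complex Lagrangian $\Lambda\subset W$. We choose the eigenspace so that, in a suitable Schr\"odinger model, $d\omega(\Lambda)$ is spanned by
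\[
 x_j\quad(j\le\dim W_0),\qquad \partial_j+x_j\quad(j>\dim W_0).
\]
The tempered distributions annihilated by these operators form a line $\C v_2$, and $\fr b_R$ preserves this line. By Lemma \ref{lem:jac}, $v_1\otimes v_2$ is a Borel vector.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:gen} for Mackey representations]
For (M0) we apply Lemmas \ref{lem:vec} and \ref{lem:M0}. For (M1) we compose a generating map with the integration $\cS(G)\to\cS(G/N)$, and replace $\bg B$ by its inverse image. The eigenvalue changes by a multiple of $\operatorname{tr}\ad|_{\fr n}$, which has no additive part.

For (M2), let $p_1:\cS(Q)\to E_1$ be a generating map, with eigenvalue $-\lambda$ on $\fr b$. Let $Y\in\fr a$. Write $\Ad(q)Y=\sum c_j(q)Y_j$ in a basis $(Y_j)$ of $\fr a$. The regular functions $c_j$ are left $A$-invariant, so $R(Y)f=-\sum L(Y_j)(c_jf)$. Since $Q$ fixes $\nu$,
\[
 p_1(R(Y)f)=-\sum\nu(Y_j)\,p_1(c_jf)=-\nu(Y)\,p_1(f).
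\]
We may thus replace $\bg B$ by $\bg B\bg A$, and then $\lambda|_{\fr a}=\nu$. By Lemma \ref{lem:little}, $(\bg B,\lambda_a)$ is a Borel pair of $\bg G$. Inducing $p_1$ gives a map $\cS(G)=\ind_Q^G\cS(Q)\to\ind_Q^GE_1$. It has dense image, and the same eigenvalue on $\fr b$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:gen} for unitary representations]
Let $\pi$ be irreducible and unitary. Then $\pi^\infty$ is topologically irreducible \cite[\S3]{Po}. By Lemma \ref{lem:vec} it suffices to find a Borel vector. We use induction on $\dim G$, and then on the number of components of $G$.

\smallskip\noindent{\bf Case 1.} A non-trivial normal unipotent subgroup acts trivially.

We pass to the quotient, and take the inverse image of the Borel pair.

\smallskip\noindent{\bf Case 2.} A commutative normal unipotent subgroup $A$ does not act by scalars.

The orbits of $G$ on the dual of $A$ are locally closed. By Mackey's theorem, $\pi$ is unitarily induced from an irreducible representation $\pi_1$ of a proper stabilizer $Q=G_\nu$, and $A$ acts by $e^\nu$ in $\pi_1$. Let $v_1$ be a Borel vector of $\pi_1$. As above we may assume $\bg A\subset\bg B$, so that Lemma \ref{lem:little} applies.

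Evaluation at the identity is a continuous map $\pi^\infty\to\pi_1^\infty$ \cite[\S5]{Po}. It is non-zero and $Q$-equivariant up to a modular character, so its image is dense. Regard $v_1$ as an antilinear functional on $\pi_1^\infty$. Its composition with the evaluation is a Borel vector of $\pi$.

\smallskip\noindent{\bf Case 3.} Neither of the above holds.

Every commutative normal unipotent subgroup acts by a $G$-invariant character $e^\nu$. The subgroup with Lie algebra $\ker\nu$ is normal and acts trivially, so $\nu$ is injective. Lemma \ref{lem:heis} gives a Jacobi datum. By the Stone--von Neumann theorem, $\pi\simeq\mathcal H\otimes\omega$ for an irreducible genuine unitary representation $\mathcal H$ of $\widetilde R$. Now Lemma \ref{lem:M0} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Let $p$ be a generating map for $E$. Since $p$ has dense image, $\eta\mapsto\eta\circ p$ embeds $\Hom_{\fr h}(E,\chi)$ into the space of solutions of \eqref{eq:equiv}. By Proposition \ref{prop:cosets} 1), only finitely many double cosets are relevant. Theorem \ref{thm:dist} gives the bound.
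\end{proof}

\begin{remark}
For a given $E$, the proof uses \eqref{eq:sph} only for the finitely many orbits which meet $\fr b^\perp_{\lambda_a}$.
\end{remark}

\section{The converse for complex groups}\label{sec:conv}

In this section $G$ is a complex linear algebraic group. Its subgroups are complex, and $\fr g$ is its Lie algebra over $\C$, so that Section \ref{sec:geom} applies to $G$ itself. Representations are those of the underlying real group.

\subsection{The representations attached to an orbit}

\begin{prop}\label{prop:std}
For each $\xi\in\fr g^*$ there are a connected solvable algebraic subgroup $B$ and a character $\lambda$ of $\fr b$ with the following properties. We write $\beta=\lambda_a$.
\begin{enumerate}
\item[\rm(a)] $\delta(G\xi;\fr b,\lambda)=0$.
\item[\rm(b)] For every continuous character $\theta$ of $B$ which is trivial on the unipotent radical, $\ind_B^G(e^{\beta-\bar\beta}\theta)$ has a finite filtration by closed subrepresentations whose successive quotients are Mackey representations.
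\item[\rm(c)] If $A$ is a normal unipotent subgroup of $G$ and $\xi|_{\fr a}$ is $G$-invariant, then $A\subset B$ and $\lambda|_{\fr a}=\xi|_{\fr a}$.
\end{enumerate}
\end{prop}

\begin{proof}
We use induction on the dimension and the number of components, as before.

\smallskip\noindent{\bf Case 1.} $\xi$ vanishes on the Lie algebra of a non-trivial normal unipotent subgroup $N$.

Take the inverse image of the pair obtained for $G/N$. All three properties are inherited, (b) by (M1).

\smallskip\noindent{\bf Case 2.} For some commutative normal unipotent subgroup $A'$, the form $\nu=\xi|_{\fr a'}$ is not $G$-invariant.

Take the pair $(B,\lambda)$ obtained for $Q=G_\nu$ and $\xi|_{\fr q}$. By (c) for $Q$, we have $A'\subset B$ and $\lambda|_{\fr a'}=\nu$. Lemma \ref{lem:little} gives (a). The group $A'$ acts on $\ind_B^Q(e^{\beta-\bar\beta}\theta)$ by the character $e^{\nu-\bar\nu}$. So (b) follows from Fact \ref{fact:ind} and (M2). If $A$ is as in (c), then $\xi([\fr a,\fr a'])=0$. Thus $A\subset Q$, and (c) for $Q$ applies.

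\smallskip\noindent{\bf Case 3.} Neither of the above holds.

The restriction of $\xi$ to the Lie algebra of any commutative normal unipotent subgroup is invariant and injective. Lemma \ref{lem:heis} gives a Jacobi datum with $\nu=\xi|_{\fr z}$. Write $\xi=\xi_{\eta,w}$ as in the proof of Lemma \ref{lem:jac}. Choose a Borel subgroup $B_R$ such that $\eta$ vanishes on its nilradical, and a $B_R$-stable Lagrangian $\Lambda$. Define $B$ and $\lambda$ as in that lemma, with $\lambda=\eta$ on $\fr b_R$. Then (a) holds. For $A$ as in (c) we have $\xi([\fr u,\fr a])=0$. So $\fr a\subset\fr z$, and (c) holds.

The metaplectic cover splits over a complex symplectic group, so the representation $\omega$ with central character $e^{\nu-\bar\nu}$ extends to $G$. The restriction of $\ind_B^{B_RU}(e^{\beta-\bar\beta}\theta)$ to $U$ is the Schr\"odinger model of $\omega^\infty$. By Schur's lemma, this induced representation is $\theta'\otimes\omega^\infty$ for a character $\theta'$ of $B_R$. Fact \ref{fact:ind} now gives
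\[
 \ind_B^G(e^{\beta-\bar\beta}\theta)\simeq(\ind_{B_R}^R\theta')\hot\omega^\infty .
\]
The first factor is a smooth principal series, and has finite length. The second is nuclear. Hence (b) follows from (M0).
\end{proof}

\subsection{Measures on relevant double cosets}

\begin{lemma}\label{lem:meas}
Let $H,B\subset G$ be connected algebraic subgroups with additive characters $\ell,\beta$, and assume that $B$ is solvable. Put $K=H\times B$ and $\kappa(h,b)=\ell(h)-\beta(b)$. Then each relevant double coset $D$ carries a non-zero complex measure $T_D$ which is a tempered distribution on $G$ and satisfies
\begin{equation}\label{eq:TD}
 T_D(k\cdot f)=e^{\kappa(k)-\overline{\kappa(k)}}\,|\alpha(k)|^2\,T_D(f)\qquad(k\in K)
\end{equation}
for some algebraic homomorphism $\alpha:K\to\C^\times$. Here $((h,b)\cdot f)(x)=f(h^{-1}xb)$.
\end{lemma}

\begin{proof}
Let $g\in D$. The stabilizer $K_g$ embeds into $B$. Any algebraic homomorphism $K_g\to\C^\times$ factors through the image of $K_g$ in the torus $B/R_u(B)$, and so extends to $K$. We apply this to the determinant of the action on $T_gD$. It follows that $D$ has a nowhere vanishing $K$-semi-invariant regular form $\Omega$ of top degree.

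By Chevalley's theorem, $H$ is the stabilizer of a line $\C v$ in a rational $G$-module $V$. Under $x\mapsto[x^{-1}v]$, the set $D$ is the inverse image of a $B$-orbit $D'\subset\mathbb P(V)$. By the Lie--Kolchin theorem, the homogeneous coordinate ring of $\overline{D'}$ contains a homogeneous $B$-eigenvector $F\neq0$ which vanishes on $\overline{D'}\setminus D'$. The function $\varphi(x)=F(x^{-1}v)$ is regular on $\overline D$ and $K$-semi-invariant, and $D=\{\varphi\ne0\}$.

Embed $G$ as a closed subvariety of $\C^n$. For large $N$, the form $\varphi^N\Omega$ is the restriction to $D$ of a polynomial differential form on $\C^n$. So the measure $|\varphi^N\Omega|^2$ is at most a polynomial times the Euclidean volume on $D$. This volume grows polynomially, and hence the measure is tempered. Under $K$ it transforms by $|\alpha|^2$, for some $\alpha$.

Finally, $\kappa$ is trivial on $K_g$, because $D$ is relevant and $\C$ is torsion-free. So $\Phi(k\cdot g)=e^{\kappa(k)-\overline{\kappa(k)}}$ is a well-defined continuous function of modulus one on $D$. We put $T_D=\Phi\,|\varphi^N\Omega|^2$.
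\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
(i) $\Rightarrow$ (ii). The complexification of the real group $G$ is $G\times\overline G$. For $\chi\in\mathcal X_\ell$, the additive part of $d\chi$ is $(\ell,-\bar\ell)$. The pair $(H\times\overline H,(\ell,-\bar\ell))$ is spherical, since \eqref{eq:sph} is preserved by conjugation, change of sign and products. So Theorem \ref{thm:A} applies.

The implication (ii) $\Rightarrow$ (iii) is trivial.

(iii) $\Rightarrow$ (i). Suppose that the orbit $G\xi$ violates \eqref{eq:sph}, and take $(B,\lambda)$ from Proposition \ref{prop:std}. By Proposition \ref{prop:cosets} 2), uncountably many double cosets $D$ are relevant for $(\ell,\beta)$. There are only countably many algebraic homomorphisms $K\to\C^\times$. Hence infinitely many of the measures $T_D$ satisfy \eqref{eq:TD} with the same $\alpha$. They are carried by disjoint sets, and so are linearly independent.

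By Fact \ref{fact:ind}, these measures define functionals on a representation $\ind_B^G(e^{\beta-\bar\beta}\theta)$, where $\theta$ is trivial on the unipotent radical of $B$. They transform under $H$ by $\chi=e^{\ell-\bar\ell}\,|\alpha|_H|^2\in\mathcal X_\ell$. By Proposition \ref{prop:std} (b), one of the finitely many Mackey subquotients $E$ has $\dim\Hom_H(E,\chi)=\infty$.
\end{proof}

\section{Applications and examples}\label{sec:app}

\subsection{Symmetric spaces}

\begin{proof}[Proof of Corollary \ref{cor:sym}]
Write $\fr g=\fr h\oplus\fr g^{-\sigma}$, and let $\xi\in\cO\cap\fr h^\perp$. The involution $\sigma$ changes the sign of the form $\xi([\cdot,\cdot])$. Hence the images of $\fr h$ and $\fr g^{-\sigma}$ in the symplectic space $\fr g/\fr g_\xi=T_\xi\cO$ are complementary isotropic subspaces. Both are therefore Lagrangian.

The tangent space of $\cO\cap\fr h^\perp$ at $\xi$ lies in the orthogonal complement of the image of $\fr h$. So \eqref{eq:sph} holds with $\ell=0$, and 1) follows from Theorem \ref{thm:A}.

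The group $G$ is of type I. For almost every $\pi$, its multiplicity in $L^2(G/H)$ is at most $\dim\Hom_H(\pi^\infty,\chi)$, where $\chi$ is the square root of a quotient of modular functions \cite{Pe}. This character is trivial on the unipotent radical of $H$, so 2) follows from 1).
\end{proof}

\subsection{Branching laws}

\begin{cor}
Let $H\subset G$ be real algebraic groups. Suppose that
\[
 \dim\{\xi\in\cO:\xi|_{\fr h}\in\cO'\}\le\tfrac12(\dim\cO+\dim\cO')
\]
for all coadjoint orbits $\cO$ of $\bg G$ and $\cO'$ of $\bg H$. Then
\[
 \dim\Hom_H(\pi^\infty,\tau^\infty)\le C(G\times H)
\]
for all irreducible unitary representations $\pi$ of $G$ and $\tau$ of $H$.
\end{cor}

\begin{proof}
The hypothesis says that the identity component of the diagonal copy of $\bg H$ is spherical in $\bg G\times\bg H$. Take generating maps $p$ for $\pi^\infty$ and $p'$ for $\bar\tau^\infty$. By the kernel theorem, an intertwining operator $\Psi$ defines a tempered distribution $f\otimes f'\mapsto\langle\Psi p(f),p'(f')\rangle$ on $G\times H$, which determines $\Psi$. This distribution satisfies \eqref{eq:equiv} for the diagonal subgroup and the product of the two Borel pairs. Now apply Proposition \ref{prop:cosets} 1) and Theorem \ref{thm:dist}.
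\end{proof}

\subsection{Semidirect products}

For a semidirect product with a vector group, Definition \ref{df:sph} can be read off from a linear action.

\begin{prop}
Let $\bg G=\bg L\ltimes V$ for a rational $\bg L$-module $V$, and let $\bg H\subset\bg L$ be connected. Then $\bg H$ is spherical in $\bg G$ if and only if the following two conditions hold:
\begin{enumerate}
\item[\rm(a)] Every $\bg L$-orbit in $V^*$ is a finite union of $\bg H$-orbits.
\item[\rm(b)] For every $\nu\in V^*$, the identity component of $\bg H_\nu$ is spherical in $\bg L_\nu$.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma \ref{lem:little}, a coadjoint orbit $\cO$ is given by an $\bg L$-orbit $Y\subset V^*$ and an equivariant family of coadjoint orbits $\cO_\nu\subset\fr l_\nu^*$ $(\nu\in Y)$. We have $\dim\cO=2\dim Y+\dim\cO_\nu$. A form on $\fr l_\nu$ which vanishes on $\fr h_\nu$ has an affine space of extensions to $\fr l$ vanishing on $\fr h$, of dimension $\dim Y-\dim\bg H\nu$. So the part of $\cO\cap\fr h^\perp$ over $\bg H\nu$ has dimension
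\[
 \dim Y+\dim(\cO_\nu\cap\fr h_\nu^\perp).
\]
When $\cO_\nu=\{0\}$, these parts are disjoint and irreducible, of dimension $\frac12\dim\cO$. Thus \eqref{eq:sph} for such orbits is equivalent to (a). If (a) holds, then $\delta(\cO;\fr h,0)=\max_{\nu\in Y}\delta(\cO_\nu;\fr h_\nu,0)$, so \eqref{eq:sph} for all orbits is equivalent to (b).
\end{proof}

\subsection{Two examples}

We close with two features which do not occur for reductive groups.

\begin{exmp}[Generic orbits do not suffice]\label{ex:gen}
Let $\fr g$ have basis $X,X',Y,Z,Z'$, with non-zero brackets $[X,Y]=Z$ and $[X',Y]=Z'$. Put $\fr h=\C X$. An orbit on which $Z\ne0$ is a plane and meets $\fr h^\perp$ in a line, so \eqref{eq:sph} holds generically. However, the quotient of $\fr g$ by $\C X+\C Z$ is a Heisenberg algebra. In its Schr\"odinger representation every functional is $\fr h$-invariant.
\end{exmp}

\begin{exmp}[Real points do not suffice]\label{ex:real}
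Let $G=\R^2\ltimes P$, where $P$ is the space of real polynomials in $x,y$ of degree at most two. It acts irreducibly on $L^2(\R^2)$, by translations and by multiplication with $e^{ip}$ for $p\in P$. The smooth vectors form $\cS(\R^2)$. Put $H=\R\,(x^2+y^2)\subset P$.

The corresponding real coadjoint orbit is $T^*\R^2$. It meets $\fr h^\perp$ in the Lagrangian plane $x=y=0$. Nevertheless, all the functionals
\[
 f\mapsto(\partial_x+i\partial_y)^kf(0)\qquad(k\ge0)
\]
are $H$-invariant. The complex orbit meets $\fr h^\perp$ in the three-dimensional variety $x^2+y^2=0$, and so violates \eqref{eq:sph}.
\end{exmp}

\end{document}
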